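\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Temp}{Temp}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[]{AN EXISTENCE FORM OF THE LOCAL CONVERSE THEOREM FOR $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a p-adic field. The local converse theorem says that a supercuspidal representation $\pi$ of $\GL_n(F)$ is determined by the factors $\epsilon(s,\pi\times\tau,\psi)$ with $\tau$ of smaller rank. It does not say which families of monomials occur as such factors. For $n=2$ this was answered by W.-C. W. Li, in terms of a p-adic form of Barnes' lemma. In this paper we answer the question for every $n$: a family occurs if and only if it is square integrable for the Plancherel measure of $\GL_{n-1}(F)$ and satisfies a p-adic form of Gustafson's multiple Barnes integral. The criterion involves only representations of rank less than $n$. We will first reduce the problem to the unitarity of an integral transform whose kernel is the $\GL_n\times\GL_{n-1}$ $\gamma$-factor, together with a vanishing statement for integrals of $\gamma$-factors. We then prove both by studying Whittaker functions on the double cosets of the mirabolic subgroup.
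\end{abstract}

\maketitle

\section{INTRODUCTION}

Let $F$ be a finite extension of $\mathbb{Q}_p$ whose residue field has $q$ elements. Let $\psi$ be an additive character of conductor $\mathcal{O}_F$, and put $G_m=\GL_m(F)$. G. Henniart (1993, [12]) proved that a generic irreducible representation $\pi$ of $G_n$ is determined by the Rankin-Selberg factors $\gamma(s,\pi\times\tau,\psi)$, where $\tau$ runs over the generic representations of $G_m$ with $m\leq n-1$. The bound on $m$ was lowered to $n-2$ by J.-P. Chen (2006, [6]), and to $[n/2]$ by H. Jacquet and B. Liu (2018, [17]) and by J. Chai (2019, [5]).

These are uniqueness statements. A global converse theorem also produces a representation from its $L$-functions, and one can ask for the local counterpart: which families of factors come from a representation of $G_n$? Since $\gamma$-factors are multiplicative, every such family is a product of families attached to supercuspidal representations. It is the supercuspidal case that we consider. The factors are then monomials in $q^{-s}$, so the question asks for all the constraints on the root numbers and conductors of the twists of $\pi$.

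For $n=2$, H. Jacquet and R. P. Langlands found quadratic relations among the factors of the twists (Proposition 2.11 of [16]). W.-C. W. Li ([19], [20]) and P. G\'erardin and Li [9] characterized the factors of $G_2$ by an identity of this kind, and related it to Barnes' lemma. To our knowledge the question has remained open for all $n\geq 3$.

By an \emph{$\epsilon$-system of rank $n$} we mean a family of monomials
$$\E(s,\rho)=c(\rho)q^{-a(\rho)s},\qquad c(\rho)\in\mathbb{C}^{\times},\ a(\rho)\in\mathbb{Z},$$
indexed by the irreducible supercuspidal representations $\rho$ of $G_m$ for $1\leq m<n$, such that $\E(s,\rho|\det|^z)=\E(s+z,\rho)$. If the supercuspidal support $\rho_1,\dots,\rho_l$ of an irreducible representation $\tau$ consists of representations of rank less than $n$, we put $\E(s,\tau)=\prod_i\E(s,\rho_i)$ and $a(\tau)=\sum_ia(\rho_i)$.

Let $\Temp_m$ be the tempered dual of $G_m$ and $\mu_m$ its Plancherel measure, normalized as in section 2. We write $\omega_\tau$ for the central character and $\tau^\vee$ for the contragredient of $\tau$, and $\tau_1\boxplus\tau_2$ for normalized parabolic induction. In this paper we will prove the following result:

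\begin{thm}
Let $n\geq 2$, let $\E$ be an $\epsilon$-system of rank $n$, and let $\omega$ be a unitary character of $F^\times$. Fix a real number $s$ with $1-\frac{1}{2n}<s<1$. Then the following are equivalent.

(1) There is an irreducible supercuspidal representation $\pi$ of $G_n$ with central character $\omega$ such that $\epsilon(\cdot,\pi\times\rho,\psi)=\E(\cdot,\rho)$ for all supercuspidal $\rho$ of rank less than $n$.

(2) The function $\tau\mapsto\E(1,\tau)$ lies in $L^2(\Temp_{n-1},\mu_{n-1})$, and
\begin{equation}\label{barnes}
\int_{\Temp_{n-1}}\omega_\tau(-1)^n\,\E(1,\tau)\,\gamma(s,\sigma\times\tau^\vee,\psi)\,d\mu_{n-1}(\tau)
=\frac{\E(s,\sigma_1)\,\E(s,\sigma_2)}{\gamma(ns-n+1,\omega\omega_\sigma,\psi)}
\end{equation}
for all $\sigma=\sigma_1\boxplus\sigma_2$ with $\sigma_1\in\Temp_m$, $\sigma_2\in\Temp_{n-m}$ and $0<m<n$.

The representation $\pi$ in (1) is unique.
\end{thm}

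The integral in \eqref{barnes} converges absolutely, by Proposition 3.1 below. For $n=2$ the identity is of the kind used by Li. In (2) we do not assume that the root numbers have absolute value one, nor that they are stable under highly ramified twists. Both properties follow from the theorem.

The proof has two steps. First, we show that $\gamma(1,\pi\times\tau,\psi)$ is the kernel of a unitary operator from the $L^2$-space of the tempered dual of $G_n$, with fixed central character, onto $L^2(\Temp_{n-1})$. Hence every square integrable $\epsilon$-system is a superposition of genuine $\gamma$-factors. Second, we use \eqref{barnes} to show that the superposition is concentrated at one point. This is done by induction on the rank of the twist.

Along the way we prove the analogue of \eqref{barnes} for all pairs of tempered representations. It is a non-archimedean version of R. A. Gustafson's type $A$ integral [10], with all ramified representations included in the domain of integration. S. Derkachov and A. Manashov [8] derived Gustafson's integral by comparing spectral decompositions, and our first step is similar in spirit. The argument of section 7 adapts the one of Jacquet and Liu [17] from the difference of two representations to a superposition of representations.

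\section{RANKIN-SELBERG $\gamma$-FACTORS AND PLANCHEREL MEASURES}

We collect here the results that we will quote. Let $N_m$ be the upper triangular unipotent subgroup of $G_m$, with the character $\psi(u)=\psi(\sum_iu_{i,i+1})$. Let $e_1,\dots,e_m$ be the standard row vectors, and let $P_m=\{g: e_mg=e_m\}$ be the mirabolic subgroup. We embed $G_m$ in the upper left corner of $G_n$, and write $|g|=|\det g|$. We use the self-dual measure on $F$, product measures on $F^m$ and $N_m$, and $dg=|g|^{-m}\prod dg_{ij}$ on $G_m$. The space $N_m\backslash P_m=N_{m-1}\backslash G_{m-1}$ has the quotient measure.

We abbreviate $G=G_n$, $N=N_n$, $P=P_n$, $H=G_{n-1}$ and $N_H=N_{n-1}$. The center of $G$ is $Z\simeq G_1$. We omit $\psi$ from the notation for $\gamma$-factors.

\subsection{THE FUNCTIONAL EQUATIONS}
By a Whittaker function we mean a function $W$ on $G$, right invariant under an open subgroup, with $W(ug)=\psi(u)W(g)$ for $u\in N$. Let $0<m<n$, and let $j,k\geq0$ with $j+k=n-m-1$. Put $\beta_m=\begin{bmatrix}0&I_{n-m}\\ I_m&0\end{bmatrix}$. For $h\in G_m$ define
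$$A_jW(h)=\int_{M_{j\times m}(F)}W\left(\begin{bmatrix}h&0&0\\ x&I_j&0\\ 0&0&I_{k+1}\end{bmatrix}\right)dx,$$
$$A_j^*W(h)=\int_{M_{m\times k}(F)}W\left(\beta_m\begin{bmatrix}h&0&hx\\ 0&I_{j+1}&0\\ 0&0&I_k\end{bmatrix}\right)dx.$$
The integrands have compact support in $x$ (Lemma 2.6 of [18]). On each shell $\{|h|=q^{-l}\}$, the functions $A_jW$ and $A_j^*W$ have compact support modulo $N_m$. The compact sets can be chosen to depend on $W$ only through an open subgroup fixing it.

Let $\pi\in\Temp_n$ and $\tau\in\Temp_m$. Let $W\in\cW(\pi,\psi)$ and $W'\in\cW(\tau,\psi^{-1})$ be elements of their Whittaker models. We write Theorem 2.7 of [18] after substituting $h\mapsto w_m{}^th^{-1}$ on the dual side, where $w_m$ is the antidiagonal permutation matrix. For $m<n$ it says
\begin{multline}\label{fe}
\int_{N_m\backslash G_m}A_j^*W(h)W'(h)|h|^{s-1+\frac{n-m}{2}}dh\\
=\omega_\tau(-1)^{n-1}\gamma(s,\pi\times\tau)\int_{N_m\backslash G_m}A_jW(h)W'(h)|h|^{s-\frac{n-m}{2}}dh.
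\end{multline}
For $m=n$ and $\Phi\in C_c^\infty(F^n)$, with Fourier transform $\hat\Phi$ relative to $\psi$, it says
\begin{multline}\label{fen}
\int_{N\backslash G}W(g)W'(g)\hat\Phi(e_1{}^tg^{-1})|g|^{s-1}dg\\
=\omega_\tau(-1)^{n-1}\gamma(s,\pi\times\tau)\int_{N\backslash G}W(g)W'(g)\Phi(e_ng)|g|^sdg.
\end{multline}
Since the representations are tempered, all these integrals converge absolutely for $0<\mathrm{Re}(s)<1$ (section 8 of [18]).

We also use the following standard properties (sections 3 and 8 of [18]). The $\gamma$-factors are multiplicative, and
$$\gamma(s,\pi\times\tau)=\epsilon(s,\pi\times\tau)\,\frac{L(1-s,\pi^\vee\times\tau^\vee)}{L(s,\pi\times\tau)}.$$
For tempered representations, the $L$-factor is a product of at most $nm$ terms $(1-\alpha q^{-s})^{-1}$ with $|\alpha|\leq1$. Also $|\epsilon(s,\pi\times\tau)|=q^{-a(\pi\times\tau)(\mathrm{Re}(s)-1/2)}$, where the conductor $a(\pi\times\tau)\geq0$ is constant on connected components. So for fixed $0<s<1$, the factor $\gamma(s,\pi\times\tau)$ is continuous in $(\pi,\tau)$ and
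\begin{equation}\label{size}
|\gamma(s,\pi\times\tau)|\asymp q^{-a(\pi\times\tau)(s-1/2)}
\end{equation}
uniformly in $\pi$ and $\tau$. The two $L$-factors have no common pole, so the $\gamma$-factor is a monomial exactly when $L(s,\pi\times\tau)=1$. A tempered $\pi$ is supercuspidal if and only if this holds for all tempered $\tau$ of rank less than $n$.

For $\sigma\in\Temp_n$ and $\tau\in\Temp_{n-1}$ put
$$K_s(\sigma,\tau)=\omega_\tau(-1)^n\gamma(s,\sigma\times\tau^\vee).$$
Complex conjugation replaces unitary representations by their contragredients and $\psi$ by $\psi^{-1}$. Hence for real $s$ we have
\begin{equation}\label{conj}
\overline{\gamma(s,\sigma^\vee\times\tau)}=\omega_\sigma(-1)^{n-1}K_s(\sigma,\tau).
\end{equation}

\subsection{THE WHITTAKER-PLANCHEREL THEOREM}
Let $\cK_m=C_c^\infty(N_m\backslash P_m,\psi)$, and let $\overline{\cK}_m$ be its $L^2$-completion. They are irreducible, as a smooth and as a unitary representation of $P_m$ respectively. For $\tau\in\Temp_m$, restriction to $P_m$ is injective on $\cW(\tau,\psi)$ and its image contains $\cK_m$ [2]. The inner product $\int_{N_m\backslash P_m}W_1\overline{W_2}$ converges and is $G_m$-invariant [1]. We always use this inner product. Restriction to $P_m$ then identifies the completion of $\tau$ with $\overline{\cK}_m$.

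For $f\in C_c^\infty(N_m\backslash G_m,\psi)$, let $\hat f(\tau)$ be the linear form $W'\mapsto\int_{N_m\backslash G_m}fW'$ on $\cW(\tau,\psi^{-1})$. It lies in the Hilbert space dual $\tau^*$. The Whittaker-Plancherel theorem ([7]; section 2.14 of [3]) says that $f\mapsto\hat f$ extends to a unitary isomorphism
\begin{equation}\label{pl}
L^2(N_m\backslash G_m,\psi)\simeq\int^\oplus_{\Temp_m}\tau^*\,d\mu_m(\tau),
\end{equation}
where $\mu_m$ is the Plancherel measure. We normalize $\mu_m$ by \eqref{pl}. For example, $\mu_1$ gives mass $(1-q^{-1})^{-1}$ to each circle of characters.

Let $\Temp_{n,\omega}$ be the part of $\Temp_n$ with central character $\omega$. In the same way, $L^2(ZN\backslash G,\omega\psi)$ is the direct integral of the $\pi\in\Temp_{n,\omega}$, for a Plancherel measure which we simply denote by $\mu$. A supercuspidal $\pi$ has mass $d(\pi)=\mu(\{\pi\})>0$, its formal degree. The connected components of the tempered duals are compact, and only finitely many of them have conductor below a given bound.

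The unitary unramified twists preserve $\mu_{n-1}$. For a function $b$ on $\Temp_{n-1}$ and $l\in\mathbb{Z}$, put
$$b^{(l)}(\tau)=\frac{\log q}{2\pi}\int_0^{2\pi/\log q}b(\tau|\det|^{it})q^{ilt}dt.$$
The maps $b\mapsto b^{(l)}$ are orthogonal projections of $L^2(\mu_{n-1})$ whose sum is the identity. For an $\epsilon$-system, $\E(s,\cdot)^{(l)}$ equals $\E(s,\cdot)$ where $a(\tau)=l$, and is zero elsewhere. Therefore
\begin{equation}\label{hom}
\E(1,\cdot)^{(l)}=q^{l(s-1)}\E(s,\cdot)^{(l)}.
\end{equation}

\section{THE GAMMA TRANSFORM}

In this section we state the three results on which Theorem 1.1 rests. Let $I$ be the real interval $(1-\frac1{2n},1)$.

\begin{proposition}(\textbf{Barnes-Gustafson identity})
Let $\pi,\sigma\in\Temp_n$ and $s_1,s_2\in I$. Then $\gamma(s_1,\pi\times\cdot)$ and $K_{s_2}(\sigma,\cdot)$ lie in $L^2(\mu_{n-1})$. With $s=s_1+s_2-1$ we have
$$\int_{\Temp_{n-1}}\gamma(s_1,\pi\times\tau)K_{s_2}(\sigma,\tau)\,d\mu_{n-1}(\tau)=\frac{\gamma(s,\pi\times\sigma)}{\gamma(ns-n+1,\omega_\pi\omega_\sigma)}.$$
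\end{proposition}

As an example, let $n=2$ and $s_1=s_2$, and let $\pi=\sigma$ be supercuspidal of depth zero with trivial central character. Put $x=q^{-2s}$. The twist of $\pi$ by a character of conductor $c$ has conductor $\max(2,2c)$, so the left side is $qx+q(q-1)x^2/(1-qx)$. The right side is $qx(1-x)/(1-qx)$, which is the same.

The next proposition says that $\gamma(1,\pi\times\tau)$ is a unitary kernel. Since the factor can have a pole at $s=1$, we describe the kernel as a boundary value from $s<1$.

\begin{proposition}(\textbf{Unitarity of the gamma transform})
There is a unitary isomorphism $\cU:L^2(\Temp_{n,\omega},\mu)\longrightarrow L^2(\Temp_{n-1},\mu_{n-1})$ with the following properties, for every $s\in I$ and $c\in L^2(\mu)$.

(a) Suppose that $b(\tau)=\int c(\pi)\gamma(s,\pi\times\tau)d\mu(\pi)$ converges absolutely for every $\tau\in\Temp_{n-1}$. Then $(\cU c)^{(l)}=q^{l(s-1)}b^{(l)}$ for all $l$.

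(b) For $\sigma\in\Temp_n$, the function $\gamma(s,\cdot\times\sigma)$ lies in $L^2(\mu)$, and
$$\int c(\pi)\gamma(s,\pi\times\sigma)d\mu(\pi)=\gamma(ns-n+1,\omega\omega_\sigma)\int\cU c(\tau)K_s(\sigma,\tau)d\mu_{n-1}(\tau).$$
\end{proposition}

Now fix an $\epsilon$-system $\E$ of rank $n$ and $s\in I$. For $0<r<n$ define the closed set
$$S_r=\{\pi\in\Temp_{n,\omega}:\ \gamma(s,\pi\times\tau)=\E(s,\tau)\ \text{for all}\ \tau\in\Temp_m,\ m\leq r\}.$$
Twisting $\tau$ by $|\det|^{it}$ shows that for $\pi\in S_r$ the equality holds identically in $s$. We let $\Temp_0$ be one point, at which $\gamma$ and $\E$ are equal to $1$.

\begin{proposition}(\textbf{Vanishing of superpositions})
Let $2\leq r<n$. Let $c\in L^2(\mu)$ have compact support contained in $S_{r-1}$. Suppose that
$$\int c(\pi)\gamma(s,\pi\times\tau)d\mu(\pi)=0$$
for all $\tau\in\Temp_m$ with $0\leq m\leq n-r$. Then $c=0$.
\end{proposition}

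Propositions 3.1 and 3.2 will be proved in section 6, and Proposition 3.3 in section 7.

\section{PROOF OF THE MAIN THEOREM}

Here we deduce Theorem 1.1 from the three propositions.

\begin{proof}(\textbf{Proof of Theorem 1.1})
Suppose that (1) holds. By multiplicativity, $\gamma(s,\pi\times\tau)=\E(s,\tau)$ for all tempered $\tau$ of rank less than $n$. Let $c$ be $d(\pi)^{-1}$ times the characteristic function of $\{\pi\}$. Proposition 3.2(a) and \eqref{hom} give $\cU c=\E(1,\cdot)$. So $\E(1,\cdot)$ is square integrable, and it determines $\pi$ because $\cU$ is injective. Proposition 3.2(b) for this $c$ is \eqref{barnes}.

Conversely, suppose that (2) holds, and put $c=\cU^{-1}\E(1,\cdot)$. Then $c\neq0$. By Proposition 3.2(b), the identity \eqref{barnes} becomes
\begin{equation}\label{mult}
\int c(\pi)\gamma(s,\pi\times\sigma_1)\gamma(s,\pi\times\sigma_2)d\mu(\pi)=\E(s,\sigma_1)\E(s,\sigma_2),
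\end{equation}
for tempered $\sigma_1,\sigma_2$ of positive ranks with sum $n$. The integral converges absolutely. We will show by induction on $r$ that $c$ is supported on $S_r$.

Let $\chi\in\Temp_1$, and put
$$c_\chi(\pi)=c(\pi)\,\gamma(s,\pi\times\chi)/\E(s,\chi).$$
As $s>\frac12$, the factor $\gamma(s,\pi\times\chi)$ is bounded in $\pi$ by \eqref{size}. So $c_\chi\in L^2(\mu)$. By \eqref{mult} we have $\int c_\chi(\pi)\gamma(s,\pi\times\tau)d\mu(\pi)=\E(s,\tau)$ for every $\tau\in\Temp_{n-1}$. Proposition 3.2(a) and \eqref{hom} now give $\cU c_\chi=\E(1,\cdot)$, that is, $c_\chi=c$. Letting $\chi$ run through a countable dense set, we see that $c$ is supported on $S_1$.

For $\pi\in S_1$ the factor $\gamma(\cdot,\pi\times1)$ is a fixed monomial, so $\pi$ has a fixed conductor. Hence $S_1$ is compact, and $c$ is integrable. We claim that \eqref{mult} holds whenever the two ranks are less than $n$ and their sum is at most $n$, rank zero included. Indeed, we can add copies of the trivial character to $\sigma_1$ and $\sigma_2$ until both ranks are positive with sum $n$. Each copy multiplies both sides by the non-zero number $\E(s,1)$.

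Let $2\leq r<n$, and assume that $c$ is supported on $S_{r-1}$. For $\rho\in\Temp_r$ put
$$c'(\pi)=c(\pi)\bigl(\gamma(s,\pi\times\rho)-\E(s,\rho)\bigr).$$
If $\tau$ has rank at most $n-r$, then
$$\int c'(\pi)\gamma(s,\pi\times\tau)d\mu(\pi)=\E(s,\rho)\E(s,\tau)-\E(s,\rho)\E(s,\tau)=0.$$
So $c'=0$ by Proposition 3.3. Letting $\rho$ run through a countable dense set, we see that $c$ is supported on $S_r$. This completes the induction.

Since $c\neq0$, there is a representation $\pi\in S_{n-1}$. Its $\gamma$-factors with all tempered representations of smaller rank are monomials. Therefore $\pi$ is supercuspidal, and these $\gamma$-factors are its $\epsilon$-factors. Every supercuspidal $\rho$ is an unramified twist of a tempered one, so (1) follows.
\end{proof}

The first paragraph of the proof and the unitarity of $\cU$ also give:

\begin{corollary}(\textbf{Orthogonality of $\epsilon$-factors})
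For supercuspidal $\pi,\pi'\in\Temp_{n,\omega}$, the integral
$$\int_{\Temp_{n-1}}\epsilon(1,\pi\times\tau)\,\overline{\epsilon(1,\pi'\times\tau)}\,d\mu_{n-1}(\tau)$$
is $d(\pi)^{-1}$ if $\pi\simeq\pi'$, and is zero otherwise.
\end{corollary}

The local Langlands correspondence ([11], [13]) matches irreducible representations of the Weil group $W_F$ with supercuspidal representations. It preserves the factors of pairs, and matches determinants with central characters. So we obtain:

\begin{corollary}(\textbf{Arithmetic form})
Let $\E$ be an $\epsilon$-system of rank $n$, viewed as a function on the irreducible representations $U$ of $W_F$ of dimension less than $n$. Then condition (2) of Theorem 1.1 holds if and only if there is an irreducible $n$-dimensional representation $V$ of $W_F$ with $\det V=\omega$ and $\epsilon(\cdot,V\otimes U,\psi)=\E(\cdot,U)$ for all such $U$.
\end{corollary}

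We make a remark on the recursive nature of the result. The coefficients of \eqref{barnes} are $\gamma$-factors of pairs of rank less than $n$, and $\mu_{n-1}$ is expressed through such factors as well [14]. The solutions are the supercuspidal representations of rank $n$, together with their factors against smaller ranks. Proposition 3.2(b) then gives their factors against rank $n$. So the supercuspidal representations of all $G_n$, and all their Rankin-Selberg factors, are obtained from Tate's factors by solving \eqref{barnes} repeatedly.

It remains to prove the propositions of section 3.

\section{PREPARATIONS ON THE OPEN CELL}

We need three things: uniform control of Whittaker functions in families, coordinates on the open $(ZN,P)$-double coset, and a formula for the $G_n\times G_n$ $\gamma$-factor as an integral over that coset.

\subsection{WHITTAKER FUNCTIONS IN FAMILIES}
For $\phi\in\cK_n$ and $\pi\in\Temp_n$, let $W_{\pi,\phi}\in\cW(\pi,\psi)$ be the function whose restriction to $P$ is $\phi$.

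\begin{lemma}
Fix $\phi\in\cK_n$. For each $g$, the value $W_{\pi,\phi}(g)$ is continuous in $\pi$. For $\pi$ in a compact set, the functions $W_{\pi,\phi}$ are right invariant under a common open subgroup.
\end{lemma}

\begin{proof}
Both statements are local in $\pi$. Near a given point, realize the representations as induced representations $\pi_t$ on a fixed space. Their Jacquet functionals $\lambda_t$ are non-zero and depend continuously on $t$ [4]. Choose $v$ with $\lambda_t(v)\neq0$ near the given point. The functions $W_t(g)=\lambda_t(\pi_t(g)v)/\lambda_t(v)$ are continuous in $t$, are fixed by one open subgroup $K_0$, and satisfy $W_t(1)=1$. So it suffices to find a linear combination $\Theta$ of right translations such that $\Theta W|_P=\phi$ for every $K_0$-fixed Whittaker function $W$ with $W(1)=1$.

We construct by induction $\Theta_m$ such that $\Theta_mW|_{P_m}$ is a non-zero element $\phi_m\in\cK_m$ independent of $W$. Take $\Theta_1=1$. Given $\Theta_m$ with $m<n$, choose an open compact subgroup $K\subset G_m$ fixing all the functions $\Theta_mW$. Right translation by $\begin{bmatrix}I_m&y\\0&1\end{bmatrix}$ multiplies $\Theta_mW(h)$ by $\psi(e_mhy)$, for $h\in G_m$. By Fourier inversion, a suitable average of these translations multiplies it by the characteristic function of $\{h: e_mh\in e_mK\}=P_mK$. The resulting function on $G_m$ is supported on $P_mK$, and takes the value $\phi_m(p)$ at $pk$. This defines $\Theta_{m+1}$ and $\phi_{m+1}$. Finally, $\phi$ is a linear combination of translates of $\phi_n$, because $\cK_n$ is irreducible.
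\end{proof}

By section 2.2 we obtain a $P$-equivariant unitary isomorphism
\begin{equation}\label{first}
L^2(\mu)\,\hat\otimes\,\overline{\cK}_n\longrightarrow L^2(ZN\backslash G,\omega\psi),\qquad c\otimes\phi\mapsto W_{c,\phi}.
\end{equation}
If $c$ has compact support and $\phi\in\cK_n$, then $W_{c,\phi}$ is the Whittaker function
$$W_{c,\phi}(g)=\int c(\pi)W_{\pi,\phi}(g)d\mu(\pi).$$
To see this, pair both sides with a test function and use Lemma 5.1 to exchange the integrals.

\subsection{THE CELLS AND THEIR MEASURES}
For $g\in G$ put $v(g)=e_ng^{-1}$. This row vector determines the coset $gP$, and $v(g'g)=v(g)g'^{-1}$. For $0\leq m<n$, let $C_m$ be the set of $g$ for which the first non-zero entry of $v(g)$ is in position $n-m$. Then
$$G=\bigsqcup_{m=0}^{n-1}C_m,\qquad C_0=ZP,\qquad C_m=ZN\beta_mP\quad(m>0).$$
This is the decomposition used in [6] and [17]. The cell $C_{n-1}$ is open, and its complement has measure zero. Put
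$$w=\begin{bmatrix}0&1\\(-1)^{n-1}I_{n-1}&0\end{bmatrix},\qquad u(y)=\begin{bmatrix}I_{n-1}&y\\0&1\end{bmatrix}\quad(y\in F^{n-1}).$$
We have the integration formulas
\begin{equation}\label{int1}
\int_{ZN\backslash G}f(g)dg=\int_{F^{n-1}}\int_{N_H\backslash H}f(whu(y))|h|\,dh\,dy,
\end{equation}
\begin{equation}\label{int2}
\int_{N_m\backslash G_m}f(g)|g|\,dg=\int_{F^m}\int_{N_m\backslash P_m}f(pg_\xi)\,dp\,d\xi,
\end{equation}
where $g_\xi$ is any matrix with last row $\xi$. For the first, write $g=z\begin{bmatrix}1&x\\0&I\end{bmatrix}whu(y)$; the Jacobian gives $dg=|h|\,d^\times z\,dx\,dh\,dy$. For the second, write $g=\begin{bmatrix}h&y\\0&1\end{bmatrix}\begin{bmatrix}I&0\\\xi'&\xi_m\end{bmatrix}$; the Jacobian gives $|g|\,dg=dy\,dh\,d\xi$.

The sign in $w$ absorbs the sign in \eqref{fe}. So for $m=n-1$ that equation reads
\begin{equation}\label{fe1}
\int_{N_H\backslash H}W(wh)W'(h)|h|^{s-\frac12}dh=\gamma(s,\pi\times\tau)\int_{N_H\backslash H}W(h)W'(h)|h|^{s-\frac12}dh.
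\end{equation}

\subsection{THE $\gamma$-FACTOR AS AN INTEGRAL OVER THE OPEN CELL}
The next lemma is related to the formulas of D. Soudry [22] and F. Shahidi [21], which write a $\gamma$-factor as an abelian $\gamma$-factor times a Mellin transform of Bessel functions. The equation \eqref{fen} is used for a similar purpose in the computation of formal degrees in [15]. We need a version that converges absolutely and has no ramification hypothesis.

\begin{lemma}
Let $\pi,\sigma\in\Temp_n$, $W\in\cW(\pi,\psi)$, $W'\in\cW(\sigma,\psi^{-1})$, and $1-\frac1n<s<1$. Then
\begin{multline*}
\int_{F^{n-1}}\int_{N_H\backslash H}(WW')(whu(y))|h|^sdh\,dy\\
=\frac{\omega_\sigma(-1)^{n-1}\gamma(s,\pi\times\sigma)}{\gamma(ns-n+1,\omega_\pi\omega_\sigma)}\int_{N_H\backslash H}(WW')(h)|h|^{s-1}dh,
\end{multline*}
and the integrals converge absolutely.
\end{lemma}

\begin{proof}
Put $\eta=\omega_\pi\omega_\sigma$. For $g=z^{-1}whu(y)$ we have $e_1{}^tg^{-1}=(-z\,{}^ty,z)$. So by \eqref{int1}, the left side of \eqref{fen} is
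\begin{equation}\label{dual}
\int_{F^{n-1}}\left(\int_{N_H\backslash H}(WW')(whu(y))|h|^sdh\right)\left(\int_{F^\times}\hat\Phi(-z\,{}^ty,z)\eta^{-1}(z)|z|^{n-ns}d^\times z\right)dy.
\end{equation}

We first prove convergence. Let $J(g)=\int_{N_H\backslash H}|(WW')(whg)|\,|hg|^sdh$. It is a locally constant function on $G$ with values in $[0,\infty]$. Let $Q$ be the lower triangular parabolic subgroup of type $(n-1,1)$. If $g'\in Q$ has lower right entry $z$, then $J(g'g)=|z|^{ns}J(g)$. By the absolute convergence of \eqref{dual}, $J(u(y))$ is finite for almost all $y$. So $J$ is finite on a dense set, hence everywhere. In the Iwasawa decomposition of $u(y)$ relative to $Q$ we have $|z|=\max(1,\|y\|)^{-1}$. Therefore $J(u(y))\ll\max(1,\|y\|)^{-ns}$, which is integrable since $ns>n-1$.

Now take $\Phi=\Phi_l\otimes\varphi$. Here $\Phi_l$ is the characteristic function of $(\mathfrak{p}_F^l)^{n-1}$ divided by its volume, and $\varphi\in C_c^\infty(F^\times)$ is chosen with $\int\varphi(z)\eta(z)|z|^{ns-n+1}d^\times z=1$. As $l\to\infty$, $\hat\Phi_l$ increases to $1$. Since $n-ns>0$, dominated convergence applies to \eqref{dual}. By Tate's functional equation, the limit is $\gamma(ns-n+1,\eta)$ times the left side of the lemma. This factor is finite and non-zero, because $0<ns-n+1<1$.

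By \eqref{int2}, the integral on the right side of \eqref{fen} is $\int_{F^n}\Phi(\xi)D(\xi)d\xi$, where
$$D(\xi)=\int_{N\backslash P}(WW')(pg_\xi)|pg_\xi|^{s-1}dp.$$
The function $D$ is locally constant on $F^n-\{0\}$, and $D(z\xi)=\eta(z)|z|^{ns-n}D(\xi)$. So for large $l$ the integral equals $D(e_n)$. This is the integral on the right side of the lemma.
\end{proof}

\section{ANALYSIS OF THE OPEN CELL}

We will decompose $L^2(ZN\backslash G,\omega\psi)$ under $P$ in a second way, using the Plancherel theorem for $H$. The operator $\cU$ compares this decomposition with \eqref{first}.

\subsection{A second decomposition}
We view $\phi\in\cK_n$ as a function on $H$. Its translate by $u(y)$ is $\phi_y(h)=\psi(e_{n-1}hy)\phi(h)$. For $\tau\in\Temp_{n-1}$, let $T_\tau\phi(y)\in\tau^*$ be the linear form
$$W'\mapsto\int_{N_H\backslash H}\phi_y(h)W'(h)|h|^{\frac12}dh.$$

\begin{lemma}
For every $\tau\in\Temp_{n-1}$, the map $T_\tau$ extends to a unitary isomorphism $\overline{\cK}_n\longrightarrow L^2(F^{n-1};\tau^*)$.
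\end{lemma}

\begin{proof}
Apply \eqref{int2} with $m=n-1$. It gives $T_\tau\phi(y)=\int_{F^{n-1}}\psi(\xi y)R\phi(\xi)d\xi$, where $R\phi(\xi)$ is the linear form
$$W'\mapsto\int_{N_H\backslash P_{n-1}}\phi(pg_\xi)|pg_\xi|^{-\frac12}W'(pg_\xi)dp.$$
By section 2.2, for each $\xi\neq0$ the map $W'\mapsto W'(\cdot\,g_\xi)|_{P_{n-1}}$ is a unitary isomorphism from the completion of $\tau$ onto $L^2(N_H\backslash P_{n-1},\psi^{-1})$. Under the dual isomorphism, $R\phi(\xi)$ is the function $p\mapsto\phi(pg_\xi)|pg_\xi|^{-1/2}$. By \eqref{int2} again, $R$ is a unitary isomorphism onto $L^2(F^{n-1};\tau^*)$. The Fourier transform is unitary too.
\end{proof}

Combining Lemma 6.1 with \eqref{pl} for $H$, we obtain a unitary isomorphism
$$\cT:L^2(\mu_{n-1})\,\hat\otimes\,\overline{\cK}_n\longrightarrow L^2\bigl((N_H\backslash H)\times F^{n-1},\psi\bigr).$$
It is defined by the rule that the Whittaker transform of $h\mapsto\cT(b\otimes\phi)(h,y)$ at $\tau$ is $b(\tau)T_\tau\phi(y)$.

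By \eqref{int1}, the map that sends $f$ to the function $(h,y)\mapsto|h|^{1/2}f(whu(y))$ identifies $L^2(ZN\backslash G,\omega\psi)$ with the target of $\cT$. With this identification $\cT$ is $P$-equivariant. For $u(y)$ this is clear. For $h_0\in H$ it follows from $u(y)h_0=h_0u(h_0^{-1}y)$, since multiplication by $b(\tau)$ commutes with right translation by $h_0$.

Now compare $\cT$ with \eqref{first}. Since $\overline{\cK}_n$ is irreducible, Schur's lemma gives a unitary isomorphism $\cU:L^2(\mu)\longrightarrow L^2(\mu_{n-1})$ such that
\begin{equation}\label{defU}
|h|^{\frac12}W_{c,\phi}(whu(y))=\cT(\cU c\otimes\phi)(h,y).
\end{equation}

\subsection{The kernel of the transform}
From now on we fix $\phi\in\cK_n$ of norm $1$, supported where $|h|=1$. We write $W_\pi=W_{\pi,\phi}$ and $W_c=W_{c,\phi}$. For $W=W_\pi$ and $W'=\overline{W_{\sigma^\vee}}$, the integral on the right side of Lemma 5.2 is $1$. Hence for $1-\frac1n<s<1$,
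\begin{equation}\label{star}
\iint(W_\pi\overline{W_{\sigma^\vee}})(whu(y))|h|^sdh\,dy=\frac{\omega_\sigma(-1)^{n-1}\gamma(s,\pi\times\sigma)}{\gamma(ns-n+1,\omega_\pi\omega_\sigma)}.
\end{equation}
Taking $\sigma=\pi^\vee$, we see that in this range
\begin{equation}\label{bounded}
\iint|W_\pi(whu(y))|^2|h|^sdh\,dy\quad\text{is bounded for $\pi$ in a compact set.}
\end{equation}

\begin{lemma}
Let $\pi\in\Temp_n$ and $s\in I$. Then $\gamma(s,\pi\times\cdot)\in L^2(\mu_{n-1})$, with norm bounded for $\pi$ in a compact set, and
$$|h|^{s-\frac12}W_\pi(whu(y))=\cT\bigl(\gamma(s,\pi\times\cdot)\otimes\phi\bigr)(h,y).$$
\end{lemma}

\begin{proof}
Let $f(h,y)$ be the left side. Since $1-\frac1n<2s-1<1$, it is square integrable by \eqref{bounded}. For fixed $y$, it is right invariant in $h$ under an open subgroup, and its integrals against tempered Whittaker functions of $H$ converge absolutely. By truncating $f$, we see that these integrals compute its $L^2$ Whittaker transform.

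Apply \eqref{fe1} to the translate of $W_\pi$ by $u(y)$. Since $|h|=1$ on the support of $\phi$, the transform of $f(\cdot,y)$ at $\tau$ is $\gamma(s,\pi\times\tau)T_\tau\phi(y)$. By Lemma 6.1, $T_\tau\phi$ has norm $1$ for every $\tau$. So $\|\gamma(s,\pi\times\cdot)\|=\|f\|$, and the lemma follows.
\end{proof}

\begin{proof}(\textbf{Proof of Proposition 3.1})
Square integrability follows from Lemma 6.2 and \eqref{conj}. Since $\cT$ is unitary, Lemma 6.2 shows that the inner product of $\gamma(s_1,\pi\times\cdot)$ and $\gamma(s_2,\sigma^\vee\times\cdot)$ is the left side of \eqref{star} at $s=s_1+s_2-1$. Now use \eqref{conj} and cancel $\omega_\sigma(-1)^{n-1}$.
\end{proof}

\begin{proof}(\textbf{Proof of Proposition 3.2})
(a) Suppose first that $c$ has compact support. Integrate the identity of Lemma 6.2 against $c(\pi)d\mu(\pi)$. The integral converges in $L^2$ by the bound in that lemma, and we get
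$$|h|^{s-\frac12}W_c(whu(y))=\cT(b\otimes\phi)(h,y).$$
By \eqref{defU}, this says that $\cT(b\otimes\phi)=|h|^{s-1}\cT(\cU c\otimes\phi)$.

Multiplying a function on $H$ by $|h|^{it}$ replaces its transform at $\tau$ by its transform at $\tau|\det|^{it}$. Since $\phi$ is supported where $|h|=1$, we get $|h|^{it}\cT(b'^{(l)}\otimes\phi)=q^{-ilt}\cT(b'^{(l)}\otimes\phi)$ for any $b'\in L^2(\mu_{n-1})$. So $\cT(b'^{(l)}\otimes\phi)$ is the restriction of $\cT(b'\otimes\phi)$ to the shell $|h|=q^{-l}$. Restricting our identity to this shell gives $b^{(l)}=q^{-l(s-1)}(\cU c)^{(l)}$.

For general $c$, restrict $c$ to an increasing sequence of finite unions of components. The images under $\cU$ converge in $L^2$. By \eqref{size} and dominated convergence, the corresponding functions $b$ converge uniformly on each component of $\Temp_{n-1}$. So the identity passes to the limit.

(b) Suppose again that $c$ has compact support. By \eqref{defU} and Lemma 6.2,
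$$\int\cU c(\tau)\overline{\gamma(s,\sigma^\vee\times\tau)}d\mu_{n-1}(\tau)=\iint(W_c\overline{W_{\sigma^\vee}})(whu(y))|h|^sdh\,dy.$$
By \eqref{bounded} and the Cauchy-Schwarz inequality, we may move the integral defining $W_c$ to the outside. Then \eqref{star} and \eqref{conj} give the formula in (b). Its right side is bounded by a constant times $\|c\|$. Therefore $\gamma(s,\cdot\times\sigma)\in L^2(\mu)$, and the formula extends to all $c$ by continuity.
\end{proof}

\section{VANISHING OF SUPERPOSITIONS}

To prove Proposition 3.3 we will show that $W_c$ vanishes on every cell. The cells of small index are handled by the vanishing hypothesis. The others are reached from them by the functional equations shared by all $\pi\in S_{r-1}$.

\begin{lemma}
Let $c\in L^2(\mu)$ have compact support, and let $0\leq m<n$. Suppose that $\int c(\pi)\gamma(s,\pi\times\tau)d\mu(\pi)=0$ for all $\tau\in\Temp_m$. Then $W_c=0$ on $C_m$.
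\end{lemma}

\begin{proof}
For $m=0$ we have $W_c|_P=\phi\int c\,d\mu=0$. Let $m>0$, and expand $\gamma(z,\pi\times\tau)=\sum_l\gamma_l(\pi,\tau)q^{-lz}$ for $\mathrm{Re}(z)<1$. Applying the hypothesis to all $\tau|\det|^{it}$, we get $\int c(\pi)\gamma_l(\pi,\tau)d\mu(\pi)=0$ for all $l$.

Let $p\in P$. Apply \eqref{fe} with $j=n-m-1$ and $k=0$ to the translate of $W_\pi$ by $p$. The integral on the right involves only $\phi$, so it is a Laurent polynomial independent of $\pi$. Comparing coefficients, we find that the integral of $W_\pi(\beta_mhp)W'(h)$ over a shell is a finite linear combination of the $\gamma_l(\pi,\tau)$, with coefficients independent of $\pi$.

By Lemma 5.1 and section 2.1, this integral runs over a compact set which is uniform for $\pi$ in the support of $c$. So we can integrate against $c$. It follows that the restriction of $h\mapsto W_c(\beta_mhp)$ to each shell has zero Whittaker transform. It therefore vanishes, by \eqref{pl}.
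\end{proof}

The next lemma is the Fourier inversion argument of [17], in the form that we need.

\begin{lemma}
Let $1\leq i\leq n/2$ and $Y=\{g\in G:v(g)=e_i\}$. Let $W$ be a Whittaker function such that
$$\int_{M_{(i-1)\times i}(F)}W\left(\begin{bmatrix}I_i&0&0\\x&I_{i-1}&0\\0&0&I_{n-2i+1}\end{bmatrix}g\right)dx=0$$
for all $g\in Y$. Then $W=0$ on $Y$.
\end{lemma}

\begin{proof}
For $\Sigma\subset\{i+1,\dots,2i-1\}\times\{1,\dots,i\}$, let $\mathfrak{X}_\Sigma$ be the space of $n\times n$ matrices supported on the positions in $\Sigma$. Call $\Sigma$ \emph{null} if $\int_{\mathfrak{X}_\Sigma}W((1+X)g)dX=0$ for all $g\in Y$. The full set is null by hypothesis, and we want to show that the empty set is null.

Let $\Sigma$ be null, and suppose that $(b',a')\in\Sigma$ and $a'<i$ imply $(b',a'+1)\in\Sigma$. Let $1\leq a\leq i-1$ and $i+1\leq b\leq2i$ satisfy:

(i) if $(b',a)\in\Sigma$, then $b'<b$;

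(ii) if $(b,a')\in\Sigma$, then $a'>a$;

(iii) exactly one of the positions $(b-1,a)$ and $(b,a+1)$ lies in $\Sigma$.

\noindent We claim that $\Sigma$ stays null when that position is deleted.

Let $U$ be the matrix with entry $t$ in position $(a,b)$ and zeros elsewhere. Since $a\neq i$, we have $(1+U)Y=Y$. For $X\in\mathfrak{X}_\Sigma$ we have $X^2=0$ and $UXU=0$, so
$$(1+X)(1+U)=(1+U+XU-UX)(1+X-XUX).$$
By (i) and (ii), the first factor on the right lies in $N$. As $b\geq a+2$, the value of $\psi$ on it is $\psi(t(X_{b-1,a}-X_{b,a+1}))$. The matrix $XUX$ lies in $\mathfrak{X}_\Sigma$. It depends only on column $a$ and row $b$ of $X$, and it is zero in that column and that row. So $X\mapsto X-XUX$ preserves the measure, and for $g\in Y$ we get
$$0=\int_{\mathfrak{X}_\Sigma}W((1+X)(1+U)g)dX=\int_{\mathfrak{X}_\Sigma}\psi(t(X_{b-1,a}-X_{b,a+1}))W((1+X)g)dX.$$
The integrand is locally constant with compact support. By (iii), Fourier inversion in $t$ proves the claim.

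We delete the positions in two rounds. In the first round, take $b=2i,2i-1,\dots,i+2$ in turn. For each $b$, delete $(b-1,a)$ for $a=1,\dots,b-i-1$ in turn. At that moment each row $b'\geq b$ contains only positions in columns $a'\geq b'-i+1\geq a+2$, so (i)--(iii) hold. After this round the remaining positions are the $(b,a')$ with $a'\geq b-i+1$. In particular column $1$ is empty.

In the second round, take $a=1,\dots,i-1$ in turn, and delete $(b,a+1)$ for $i+1\leq b\leq i+a$. At that moment the columns $1,\dots,a$ are empty, so (i)--(iii) hold again. In both rounds we always delete the leftmost position of a row, so the condition on $\Sigma$ is preserved. At the end $\Sigma$ is empty.
\end{proof}

\begin{lemma}
Let $1\leq i\leq n/2$, and let $c\in L^2(\mu)$ have compact support contained in $S_i$. If $W_c=0$ on $C_m$ for all $m<n-i$, then $W_c=0$ on $C_{n-i}$.
\end{lemma}

\begin{proof}
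Let $g\in Y$. Apply \eqref{fe} with $m=i$, $j=i-1$ and $k=n-2i$ to the translate of $W_\pi$ by $g$. For $\pi\in S_i$ the $\gamma$-factor is the monomial $\E(\cdot,\tau)$. So the equation says that each shell integral on the left is a non-zero multiple of one shell integral on the right, and neither the multiple nor the matching of the shells depends on $\pi$. As in Lemma 7.1 we may integrate against $c$. Let $W$ be the translate of $W_c$ by $g$. By \eqref{pl}, we conclude that $A_{i-1}^*W=0$ implies $A_{i-1}W=0$.

The function $A_{i-1}^*W$ involves the values of $W_c$ at the points
$$g'=\beta_i\begin{bmatrix}h&0&hx\\0&I_i&0\\0&0&I_{n-2i}\end{bmatrix}g.$$
Write $e$ for the last standard row vector of $F^i$. Since $v(g)=e_i$, we have
$$v(g')=(eh^{-1},\,0,\,-ex)\,\beta_i^{-1}=(0,\,-ex,\,eh^{-1}),$$
where the block of zeros has length $i$. So $g'\in C_m$ for some $m<n-i$, and hence $A_{i-1}^*W=0$.

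Therefore $A_{i-1}W(1)=0$ for every $g\in Y$. By Lemma 7.2, $W_c$ vanishes on $Y$, and so on $C_{n-i}=ZNY$.
\end{proof}

\begin{proof}(\textbf{Proof of Proposition 3.3})
The hypothesis for $m=0$ says that $\int c\,d\mu=0$. If $\tau$ has rank at most $r-1$, then $\gamma(s,\pi\times\tau)$ is constant on the support of $c$, so its integral against $c$ vanishes as well. By Lemma 7.1, $W_c=0$ on $C_m$ for all $m\leq\max(n-r,r-1)$.

Let $\max(n-r,r-1)<m<n$, and put $i=n-m$. Then $i\leq r-1$ and $i\leq n-r$. So $c$ is supported on $S_i$, and $2i\leq n-1$. By Lemma 7.3 and induction on $m$, $W_c$ vanishes on every cell. Since \eqref{first} is an isometry, $c=0$.
\end{proof}

This completes the proof of Theorem 1.1.

\section{REFERENCES}

[1] J. Bernstein, ``$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-Archimedean case)'', Lecture Notes in Math. 1041, Springer, 1984, pp. 50--102.

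[2] I. N. Bernstein, A. V. Zelevinsky, ``Representations of the group $\GL(n,F)$, where $F$ is a non-Archimedean local field'', Russian Math. Surveys 31:3 (1976), pp. 1--68; ``Induced representations of reductive p-adic groups I'', Ann. Sci. \'Ecole Norm. Sup. (4) 10 (1977), pp. 441--472.

[3] R. Beuzart-Plessis, ``Plancherel formula for $\GL_n(F)\backslash\GL_n(E)$ and applications to the Ichino-Ikeda and formal degree conjectures for unitary groups'', Invent. Math. 225 (2021), pp. 159--297.

[4] W. Casselman, J. Shalika, ``The unramified principal series of p-adic groups II. The Whittaker function'', Compositio Math. 41 (1980), pp. 207--231.

[5] J. Chai, ``Bessel functions and local converse conjecture of Jacquet'', J. Eur. Math. Soc. 21 (2019), pp. 1703--1728.

[6] J.-P. J. Chen, ``The $n\times(n-2)$ local converse theorem for $\GL(n)$ over a p-adic field'', J. Number Theory 120 (2006), pp. 193--205.

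[7] P. Delorme, ``Formule de Plancherel pour les fonctions de Whittaker sur un groupe r\'eductif p-adique'', Ann. Inst. Fourier 63 (2013), pp. 155--217.

[8] S. E. Derkachov, A. N. Manashov, ``Spin chains and Gustafson's integrals'', J. Phys. A 50 (2017), 294006.

[9] P. G\'erardin, W.-C. W. Li, ``A functional equation for degree two local factors'', Canad. Math. Bull. 28 (1985), pp. 355--371.

[10] R. A. Gustafson, ``Some $q$-beta and Mellin-Barnes integrals on compact Lie groups and Lie algebras'', Trans. Amer. Math. Soc. 341 (1994), pp. 69--119.

[11] M. Harris, R. Taylor, ``The Geometry and Cohomology of Some Simple Shimura Varieties'', Ann. of Math. Studies 151, Princeton University Press, 2001.

[12] G. Henniart, ``Caract\'erisation de la correspondance de Langlands locale par les facteurs $\epsilon$ de paires'', Invent. Math. 113 (1993), pp. 339--350.

[13] G. Henniart, ``Une preuve simple des conjectures de Langlands pour $\GL(n)$ sur un corps p-adique'', Invent. Math. 139 (2000), pp. 439--455.

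[14] K. Hiraga, A. Ichino, T. Ikeda, ``Formal degrees and adjoint $\gamma$-factors'', J. Amer. Math. Soc. 21 (2008), pp. 283--304.

[15] A. Ichino, E. Lapid, Z. Mao, ``On the formal degrees of square-integrable representations of odd special orthogonal and metaplectic groups'', Duke Math. J. 166 (2017), pp. 1301--1348.

[16] H. Jacquet, R. P. Langlands, ``Automorphic Forms on $\GL(2)$'', Lecture Notes in Math. 114, Springer, 1970.

[17] H. Jacquet, B. Liu, ``On the local converse theorem for p-adic $\GL_n$'', Amer. J. Math. 140 (2018), pp. 1399--1422.

[18] H. Jacquet, I. I. Piatetski-Shapiro, J. Shalika, ``Rankin-Selberg convolutions'', Amer. J. Math. 105 (1983), pp. 367--464.

[19] W.-C. W. Li, ``On the representations of $\GL(2)$ I. $\epsilon$-factors and $n$-closeness'', J. Reine Angew. Math. 313 (1980), pp. 27--42.

[20] W.-C. W. Li, ``Barnes' identities and representations of $\GL(2)$ II. Nonarchimedean local field case'', J. Reine Angew. Math. 345 (1983), pp. 69--92.

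[21] F. Shahidi, ``Local coefficients as Mellin transforms of Bessel functions: towards a general stability'', Int. Math. Res. Not. 2002, no. 39, pp. 2075--2119.

[22] D. Soudry, ``The $L$ and $\gamma$ factors for generic representations of $\mathrm{GSp}(4,k)\times\GL(2,k)$ over a local non-Archimedean field $k$'', Duke Math. J. 51 (1984), pp. 355--394.

\end{document}
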